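# Every non-graph link forces topological entropy for Reeb flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let L be a possibly empty transverse link in a closed contact 3-manifold. If the exterior of L is not a graph manifold, then every Reeb flow having L as a set of closed orbits has positive topological entropy, with a lower bound controlled by the C⁰ norm of the contact form. No nondegeneracy, tightness or contact homology hypothesis is needed. It follows that the links of closed orbits of zero-entropy Reeb flows are exactly the graph links.

## 1. Results

Three-manifolds are connected and oriented, and contact forms are positive. A *graph manifold* is a compact 3-manifold that can be cut along tori into Seifert pieces. For empty or toral boundary, geometrization and [Gr, So] show that this is equivalent to vanishing of the simplicial volume ‖·‖. It is also equivalent to the absence of hyperbolic pieces in the prime and JSJ decompositions. A *graph link* is a link whose exterior is a graph manifold.

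### Previous results

- Alves and Pirnapasov [AP] proved that a transverse link L forces the bound $h_{\rm top}\ge a/\max f$ for the forms $f\lambda_0$. They assume that $\lambda_0$ is hypertight in the complement of L and that a contact homology of the complement grows exponentially. They verified this for connected bindings of supporting open books with pseudo-Anosov monodromy. Meiwes [Me] found further forcing links inside horseshoes.
- For L empty, entropy is forced by various tight contact structures [MS, Al, ACH]. Whether an overtwisted structure can force entropy is Question 1.5 of [ACH]; it is still treated as open in [GHS2].
- Colin, Dehornoy and Rechtman [CDR] proved that every *nondegenerate* Reeb flow on an irreducible non-graph manifold has positive entropy. The degenerate case, even for hyperbolic manifolds, is raised as an open problem in [AP]. Positive entropy is also known to be generic [CDHR].
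- Geiges, Hedicke and Sağlam [GHS1] constructed Bott-integrable, hence zero-entropy, Reeb flows on all closed graph manifolds.

### New results

**Theorem A.** *Let $(Y,\xi=\ker\lambda_0)$ be a closed contact 3-manifold. Let L be a transverse link, possibly empty, which is not a graph link. Then there is $a>0$ such that every contact form $\lambda=f\lambda_0$, $f>0$, whose Reeb field is tangent to L satisfies*
$$h_{\rm top}(\varphi_\lambda)\ \ge\ \frac{a}{\max f}.$$

This is the conclusion of the main theorems of [AP], under a hypothesis on the smooth link type alone. For example, every transverse hyperbolic knot forces entropy, whether or not it is fibred, in every contact structure. Among hypotheses on the smooth link type, this one is optimal.

**Corollary B.** *A link in a closed oriented 3-manifold Y is a union of closed orbits of some zero-entropy Reeb flow if and only if it is a graph link. In particular, Y carries a zero-entropy Reeb flow if and only if it is a graph manifold.*

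Thus every Reeb flow on a closed hyperbolic 3-manifold has positive entropy. This solves the problem in [AP] and answers the question of [ACH] affirmatively. We do not decide which transverse *graph* links force entropy in a given contact structure.

The main tool is a quantitative form of the Weinstein conjecture. A metric g is *adapted* to λ if $|\lambda|=1$ and $*d\lambda=2\lambda$. Call $(M,\lambda,g)$ *Λ-bounded* if g is adapted, its injectivity radius is at least $1/\Lambda$, and $|\nabla^j{\rm Rm}|,|\nabla^j\lambda|\le\Lambda$ for $j\le m_0$. Here $m_0$ is a sufficiently large universal integer.

**Theorem C.** *For every Λ there is $C_\Lambda$ with the following property. Let $(M,\lambda,g)$ be closed and Λ-bounded, and let $f>0$ be smooth. Let $\Gamma\in H_1(M;\mathbb Z)$ be such that $c_1(\ker\lambda)+2{\rm PD}(\Gamma)$ is torsion. Then Γ is represented by a finite, possibly empty, collection of closed Reeb orbits of $f\lambda$ of total period at most $C_\Lambda\max f\cdot{\rm Vol}(M,g)$.*

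Sections 2 and 3 prove Theorem C. Section 4 uses L²-torsion to construct manifolds that mostly look like covers of Y and have exponentially many torsion homology classes. Section 5 shows that a flow of small entropy cannot represent so many classes within the period allowed by Theorem C. Section 6 treats links by branched covers.

## 2. A spectral flow estimate that is linear in the energy

We use Taubes's perturbation of the Seiberg–Witten equations [Ta], with the sign conventions of [CHR]. Let M and Γ be as in Theorem C, and put $\xi=\ker\lambda$ and $V={\rm Vol}(M,g)$.

The spinor bundle is $E\oplus(E\otimes\xi)$, where $c_1(E)={\rm PD}(\Gamma)$ and ${\rm cl}(\lambda)={\rm diag}(i,-i)$. Write spinors as $\psi=(\alpha,\beta)$. A connection A on E gives the connection $A_\xi+2A$ on the determinant bundle, where $A_\xi$ is the canonical connection, determined locally by $(\lambda,g)$. Write $A_\xi+2A=A_\flat+2a$ with $A_\flat$ flat. For $r\ge1$ and a real 1-form ν, put
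$$cs(A)=-\int a\wedge da,\qquad \mathcal E(A)=i\int\lambda\wedge F_A,$$
$$\mathcal F_{r,\nu}(A,\psi)=\tfrac12(cs-r\mathcal E)+i\int\nu\wedge F_A+r\int\langle D_A\psi,\psi\rangle .$$
These functionals are gauge invariant. With $\tau(\psi)=\langle{\rm cl}(\cdot)\psi,\psi\rangle$, the critical points of $\mathcal F_{r,\nu}$ are the solutions of
$$*da=r(\tau(\psi)-i\lambda)+i*d\nu,\qquad D_A\psi=0.\tag{1}$$

In Sections 2 and 3, the constants $C$, $C_0$, $r_0$, $r_1$ and those implicit in $O(\cdot)$ depend only on Λ and on a bound for $\|\nu\|_{C^{m_0}}$. Only finitely many derivatives enter the estimates, and this fixes $m_0$. Note that $V\ge1/C$.

For any configuration $c=(A,\psi)$, put $\Psi=\sqrt{2r}\,\psi$. The extended Hessian [KM, §12] is
$$H_c=\begin{pmatrix}\mathcal S&\mathcal T^*\\ \mathcal T&D_A\end{pmatrix},\qquad \mathcal S(b,h)=(*db-dh,-d^*b),\qquad \mathcal T(b,h)=({\rm cl}(b)+h)\Psi,$$
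where b is an imaginary 1-form and h an imaginary function. Put $\mathcal D_A=\mathcal S\oplus D_A$.

Pointwise, $\mathcal T$ is $|\Psi|$ times an isometry. By the Leibniz rule, $D_A\mathcal T+\mathcal T\mathcal S$ has order zero and is bounded by $C|\nabla_A\Psi|$. Hence
$$\|H_cw\|^2\ge\|\mathcal D_Aw\|^2+\int\big(|\Psi|^2-C|\nabla_A\Psi|\big)|w|^2.\tag{2}$$

We count real dimensions, and count zero eigenvalues as positive. Define
$$\mathfrak n(c)=\tfrac12(\eta+\dim\ker)(\mathcal D_A)+{\rm sf}\,(H_{(A,t\psi)})_{0\le t\le1},\qquad \deg c=-\mathfrak n(c)-\frac{cs(A)}{4\pi^2}.$$
By the Atiyah–Patodi–Singer theorem [APS], $\deg c-\deg c'$ is the spectral flow from $H_c$ to $H_{c'}$. So deg is the Floer grading, up to an additive constant. The quantity $\mathfrak n(c)$ makes sense for every line bundle E, without the torsion condition.

**Proposition 2.1.** *There are $C_0$ and $r_0$ such that the following holds for $r\ge r_0$ and every solution c of (1). With $\mathsf E(c)=\mathcal E(A)+C_0V$,*
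$$V\le\mathsf E\le CrV,\qquad \|F_A\|_{L^2}^2\le Cr\,\mathsf E,$$
$$\Big|\deg c+\frac{cs(A)}{4\pi^2}\Big|+\dim\ker H_c\le Cr^{1/2}\,\mathsf E.\tag{3}$$

**Proof.** *Step 1: a priori bounds.* The Weitzenböck formula and (1) give
$$\nabla_A^*\nabla_A\psi+r\big(|\psi|^2\psi-(\alpha,-\beta)\big)=O(|\psi|).$$
By the maximum principle, $|\psi|^2\le1+C/r$. Also $\mathcal E=r\int(1-|\alpha|^2+|\beta|^2)+O(V)$. Pair the Weitzenböck formula with ψ, integrate, and add this expression for $\mathcal E$. The result is
$$r\int u=\mathcal E+O(V),\qquad u:=r^{-1}|\nabla_A\psi|^2+(1-|\psi|^2)^2+4|\beta|^2 .$$
Choose $C_0$ so that $\mathsf E\ge V+r\int u$. Since $|\tau(\psi)-i\lambda|^2=(1-|\psi|^2)^2+4|\beta|^2$, the bounds on $\mathsf E$ and $F_A$ follow.

Now use the metric $\hat g=rg$. In this metric ψ and $F_A$ are bounded, and (1) has uniformly bounded coefficients. Elliptic regularity in Coulomb gauge on unit balls bounds their covariant derivatives up to any fixed order. In particular, u is uniformly $\hat g$-Lipschitz.

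Let $Z=\{u\ge\delta^2\}$, where the small constant δ is fixed in Step 3. A $\hat g$-ball of radius ½ centred in Z carries a definite amount of $\int u\,d{\rm vol}_{\hat g}$. So Z is covered by m unit $\hat g$-balls, where
$$m\le Cr^{3/2}\int u\le Cr^{1/2}\mathsf E.\tag{4}$$

*Step 2: making c standard away from Z.* Let $c_I=(A_I,\psi_I)$ consist of the trivial connection and the spinor $(1,0)$, for the trivial line bundle. Off Z, the section $\alpha/|\alpha|$ trivializes E. In this trivialization $A=A_I+b$, where $|b|_g\le C(|\nabla_A\psi|_g+1)$. Thus $\|b\|^2_{L^2(M\setminus Z)}\le C\mathsf E$.

Choose a cutoff ζ with uniformly bounded $\hat g$-derivatives, equal to 0 within $\hat g$-distance 1 of Z and to 1 beyond distance 2. Put
$$c_t=(A_t,\psi_t)=\big(A-t\zeta b,\ \psi+t\zeta(\psi_I-\psi)\big),\qquad 0\le t\le1.$$
These configurations obey the derivative bounds of Step 1. Beyond distance 2 from Z, the configuration $c_1$ is isomorphic to $c_I$. Since $db=F_A$ and $b\wedge d\zeta\wedge b=0$,
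$$|cs(A_1)-cs(A)|\le C\|b\|_{L^2}\big(\|F_A\|_{L^2}+V^{1/2}\big)\le Cr^{1/2}\mathsf E.\tag{5}$$

*Step 3: there are few small eigenvalues.* Put $P_c=r^{-1/2}H_c=\hat{\mathcal D}_A+\mathcal V_\psi$. Here $\hat{\mathcal D}_A=r^{-1/2}\mathcal D_A$ is a Dirac operator for $\hat g$, and $\mathcal V_\psi$ has order zero.

Off Z we have $|\psi_t|\ge1-C\delta$ and $r^{-1/2}|\nabla_{A_t}\psi_t|\le C(\delta+r^{-1/2})$, with C independent of δ. Fix δ small and $r_0$ large. Then (2) gives
$$\|P_{c_t}w\|^2\ge\|\hat{\mathcal D}_{A_t}w\|^2+\|w\|^2-C\|w\|^2_{L^2(Z)}.$$

Let w lie in the span of the eigensections of $P_{c_t}$ with eigenvalues in $[-\frac12,\frac12]$. This inequality and the Weitzenböck formula give $\|w\|_{H^1}\le C\|w\|_{L^2(Z)}$, with norms taken for $\hat g$. Cover Z by at most Cm balls of a fixed small radius, with bounded overlap. If w has mean zero on each ball, in a radial trivialization, then the Poincaré inequality forces $w=0$. So $P_{c_t}$ has at most Cm eigenvalues in $[-\frac12,\frac12]$. In particular $\dim\ker H_c\le Cm$.

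Fix a smooth odd function χ equal to sgn outside $(-\frac12,\frac12)$. For a path $P_t$ of our operators,
$$2\,{\rm sf}(P_t)=\int_0^1{\rm Tr}\big(\dot P_t\,\chi'(P_t)\big)\,dt+\Big[{\rm Tr}\,({\rm sgn}-\chi)(P_t)\Big]_0^1.\tag{6}$$
Along the path $c_t$, the operator $\dot P_t$ is uniformly bounded. Therefore
$$|\deg c-\deg c_1|\le Cm.\tag{7}$$

*Step 4: a local formula for $\mathfrak n$.* Split the heat integral for η at time 1, and apply (6) to the path $\hat{\mathcal D}+t\mathcal V$. For any configuration $c'$ this gives
$$2\mathfrak n(c')=\int_M\vartheta_{c'}\,d{\rm vol}_{\hat g}+{\rm Tr}\,({\rm sgn}-\chi)(P_{c'}),\tag{8}$$
where $\vartheta_{c'}(x)$ is the pointwise trace, at $(x,x)$, of the kernel of
$$\frac1{\sqrt\pi}\int_0^1s^{-1/2}\,\hat{\mathcal D}e^{-s\hat{\mathcal D}^2}ds+(\chi-{\rm erf})(\hat{\mathcal D})+\int_0^1\mathcal V\,\chi'(\hat{\mathcal D}+t\mathcal V)\,dt .$$
The trace is taken before integrating in s.

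We use two standard local facts, for configurations with the derivative bounds above. Their constants depend only on those bounds and on the bounded geometry of $\hat g$.

1. *ϑ is bounded.* For the first term, $\hat{\mathcal D}$ is locally a sum of twisted Dirac operators, so ${\rm tr}(\hat{\mathcal D}e^{-s\hat{\mathcal D}^2})(x,x)=O(s^{1/2})$ by Bismut–Freed [BF]. The other terms involve Schwartz functions of elliptic operators, whose kernels are bounded by elliptic estimates.
2. *If two configurations are isomorphic on the $\hat g$-ball $B(x,R)$, their densities at x differ by $O((1+R)^{-4})$.* This follows from finite propagation speed [CGT]. Cut off the Fourier transform of each function to $(-R,R)$. The resulting kernels agree at $(x,x)$. For $R\ge1$, each fixed Schwartz seminorm of the remainder is $O(R^{-4})$. For the functions $ye^{-sy^2}$ this holds uniformly in $0<s\le1$.

By (2), $P_{c_I}^2\ge1$ for all $r\ge r_0$. So the last term of (8) vanishes for $c_I$, and $\mathfrak n(c_I)$ is independent of $r\ge r_0$. Evaluating (8) at $r=r_0$ gives $|\mathfrak n(c_I)|\le CV$.

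Comparing (8) for $c_1$ and $c_I$ gives
$$|\mathfrak n(c_1)-\mathfrak n(c_I)|\le Cm+C\int_M\big(1+{\rm dist}_{\hat g}(x,Z)\big)^{-4}d{\rm vol}_{\hat g}\le C(m+V).$$
For the last inequality, $\hat g$-balls of radius $R\le2\sqrt r$ have volume $O(R^3)$, so points within distance $\sqrt r$ of Z contribute $O(m)$. The other points contribute at most $r^{-2}r^{3/2}V$.

Hence $|\deg c_1+cs(A_1)/4\pi^2|\le C(m+V)$. Together with (4), (5) and (7), this proves (3). ∎

Since $|\int\nu\wedge F_A|\le CV^{1/2}(r\mathsf E)^{1/2}$, every solution also satisfies
$$\big|\mathcal F_{r,\nu}(c)+\tfrac r2\mathcal E(A)+2\pi^2\deg c\big|\le Cr^{1/2}\mathsf E(c).\tag{9}$$
A reducible solution has $cs=\frac12r^2V+O(rV)$ by (1). Therefore, for reducible c,
$$\deg c=-\frac{r^2V}{8\pi^2}+O(r^{3/2}V),\qquad \dim\ker H_c=O(r^{3/2}V).\tag{10}$$

## 3. Proof of Theorem C

After a small perturbation and doubling Λ, we may assume that λ is nondegenerate and that g comes from a generic compatible complex structure on ξ.

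We use monopole Floer homology with $\mathbb Z/2$ coefficients [KM]. One adds to $\mathcal F_{r,\nu}$ a small generic function with tame gradient $\mathfrak q$. We choose the norm on perturbations to dominate the supremum of this function.

The irreducible critical points span $C^o$. Each reducible critical point contributes a tower of generators of increasing degrees to $C^s$, and a tower of decreasing degrees to $C^u$. The three complexes are
$$\check C=C^o\oplus C^s,\qquad \hat C=C^o\oplus C^u,\qquad \bar C=C^s\oplus C^u.$$
We normalize the spectral flow grading, by a real shift, to agree with deg. Continuation maps preserve this grading.

For small $\mathfrak q$, compactness puts each critical point near a solution c of (1). Only the zero eigenvalues of $H_c$ can change sign under the perturbation. So a generator of degree k near c satisfies
$$k\ge\deg c-2\quad\text{if it lies in }\check C,\tag{11}$$
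$$k\le\deg c+\dim\ker H_c+2\quad\text{if it lies in }\hat C.\tag{12}$$

**Lemma 3.1.** *There is a nonzero class $\sigma\in\widehat{HM}{}^k$ with $k\ge-CV$, where C depends only on Λ.*

**Proof.** Take $\nu=0$, $r=r_0$ and $\mathfrak q$ small. By (9)–(11), reducible critical points have $\mathcal F=O(V)$, and generators of $C^s$ have degree at least $-CV$. An irreducible generator of degree j has $\mathcal F\ge-2\pi^2j-CV$.

Hence there is $C'=C'(\Lambda)$ such that, for $j\le-C'V$, we have $C^s_j=0$ and every irreducible generator of degree j has larger $\mathcal F$ than every reducible. In these degrees the chain map $i:\bar C_j\to\check C_j=C^o_j$ counts downward gradient trajectories from reducibles to irreducibles [KM, §22]. There are none, so $i=0$.

By the long exact sequence, $\widehat{HM}_{j+1}\to\overline{HM}_j$ is onto. For a torsion spin-c structure, $\overline{HM}_*$ is nonzero and 2-periodic [KM, §35.1]. So $\widehat{HM}_{j+1}\ne0$ for one of the two largest such j. Cohomology is dual to homology. ∎

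Fix this σ. For each cocycle representing σ, take the minimum of the perturbed functional over its generators. Let $\rho(r,\nu,\mathfrak q)$ be the maximum of these minima. This construction comes from [Ta]; the use of the limit $\mathfrak q\to0$ follows Sun [Su].

**Lemma 3.2.** *The limit $\rho(r,\nu)=\lim_{\mathfrak q\to0}\rho(r,\nu,\mathfrak q)$ exists and is locally Lipschitz along affine paths in $(r,\nu)$. Call a solution c a* carrier *if $\mathcal F_{r,\nu}(c)=\rho(r,\nu)$, it satisfies (12), and, when irreducible, it satisfies (11). Carriers exist. Wherever ρ is differentiable along an affine path, some carrier satisfies*
$$\dot\rho=-\tfrac12\dot r\,\mathcal E(A)+i\int\dot\nu\wedge F_A.$$

**Proof.** Use the variables $(A,\Psi)$, in which $\mathcal F$ is affine in $(r,\nu)$. Constants K in this proof may depend on M and, locally uniformly, on the parameters.

The Weitzenböck formula gives
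$$\|{*da}-\tfrac12\tau(\Psi)\|^2+\|D_A\Psi\|^2=\|da\|^2+\|\nabla_A\Psi\|^2+\tfrac14\int\big(|\Psi|^4+{\rm scal}\,|\Psi|^2\big).$$
So $\|F_A\|_{L^2}\le K(1+\|{\rm grad}\,\mathcal F\|_{L^2})$ at every configuration. This persists under small tame perturbations.

Interpolate, over a unit time interval, between two sets of parameters $(r,\nu,\mathfrak q)$ at distance $\varepsilon\le1$. During that interval a continuation trajectory satisfies
$$\tfrac d{dt}\mathcal F\le-\|{\rm grad}\,\mathcal F\|^2+K\varepsilon(1+\|{\rm grad}\,\mathcal F\|)\le K'\varepsilon .$$
At other times $\mathcal F$ does not increase. So continuation maps shift the filtration by at most $K'\varepsilon$. This proves the existence of the limit and the Lipschitz property.

Generators that realize the max–min converge, along a subsequence as $\mathfrak q\to0$, to a carrier. Limits of carriers are carriers, since deg is lower semicontinuous and $\deg+\dim\ker H$ is upper semicontinuous.

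Finally, let $t_j\to t$ along an affine path. Choose carriers $c_j$ at $t_j$ which converge, after passing to a subsequence and changing gauge, to a carrier c at t. Then $\|{\rm grad}\,\mathcal F_t(c_j)\|=O(|t_j-t|)$. On a Coulomb slice, $\mathcal F_t$ is analytic with elliptic Hessian. The Łojasiewicz–Simon inequality [Si] therefore gives, for some $\theta>0$,
$$|\mathcal F_t(c_j)-\mathcal F_t(c)|\le K\|{\rm grad}\,\mathcal F_t(c_j)\|^{1+\theta}=o(|t_j-t|).$$
Thus $\rho(t_j)-\rho(t)=(\mathcal F_{t_j}-\mathcal F_t)(c_j)+o(|t_j-t|)$, which gives the formula. ∎

We now follow Taubes's differential inequality argument, using (3). Take $\nu=0$. By (10), (12) and Lemma 3.1, there is $r_1=r_1(\Lambda)$ such that all carriers are irreducible for $r\ge r_1$. Put
$$v(r)=-\frac2r\big(\rho(r,0)+2\pi^2k\big)+C_0V .$$
By (3), (9), (11) and (12), every carrier satisfies
$$|v-\mathsf E(c)|\le Cr^{-1/2}\mathsf E(c).\tag{13}$$
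Enlarge $r_1$ so that $\frac12\mathsf E\le v\le2\mathsf E$. By Lemma 3.2, for almost every $r\ge r_1$,
$$|v'|=\frac{|\mathsf E(c)-v|}{r}\le Cr^{-3/2}\,v .$$
The function $r^{-3/2}$ is integrable at infinity, and $v(r_1)\le Cr_1V$. Hence $v\le CV$ for all $r\ge r_1$, and
$$\limsup_{r\to\infty}\frac{-\rho(r,0)}r\le CV,\qquad C=C(\Lambda).\tag{14}$$

Under Taubes's isomorphism, σ is a nonzero class in $ECH(M,\xi,\Gamma)$. Let $c_\sigma(\lambda)$ be its spectral invariant. For a suitable smooth $\nu_*$, the functional of [CHR, §2.5] is $\mathcal F_{r,\nu_*}$ plus a constant independent of r. By [CHR, Lemma 2.5 and Proposition 2.6], its max–min value is continuous and piecewise smooth for large r, with derivative tending to $-\pi c_\sigma(\lambda)$. So
$$-\rho(r,\nu_*)/r\to\pi c_\sigma(\lambda).$$

We have no uniform bound on $\nu_*$, but it does not affect the limit. In this paragraph only, let the constants depend on $\nu_*$, and define $v(r,s)$ as above using $\nu=s\nu_*$, $0\le s\le1$. For large r, (13) holds again. Lemma 3.2 gives
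$$|\partial_sv|\le\tfrac2r\|\nu_*\|_{L^2}\|F_A\|_{L^2}\le Cr^{-1/2}v.$$
Since $v(r,0)$ is bounded, $v(r,1)-v(r,0)\to0$ as $r\to\infty$.

It follows from (14) that $c_\sigma(\lambda)\le CV$, with C depending only on Λ.

Monotonicity and scaling of ECH spectral invariants [Hu] give $c_\sigma(f\lambda)\le\max f\cdot c_\sigma(\lambda)$. If $f\lambda$ is nondegenerate, $c_\sigma(f\lambda)$ is the total period of an orbit set in the class Γ. For general f, approximate $f\lambda$ smoothly by nondegenerate forms. Their periods have a common positive lower bound, so the number of orbits, counted with multiplicity, stays bounded. The Arzelà–Ascoli theorem gives a limiting collection in the class Γ. ∎

## 4. Manifolds with large torsion

Let $Y_1$ be the mapping torus of a diffeomorphism μ of a closed oriented surface S of genus $\gamma\ge2$. Suppose that the total volume $\mathsf v$ of the hyperbolic pieces of $Y_1$ is positive. In this section C depends only on S.

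Give S a cell structure with one vertex, 2γ edges and one face. Assume that μ fixes the vertex. Let $R\subset S$ be a regular neighbourhood of the 1-skeleton.

Choose nested characteristic subgroups $\pi_k$ of finite index $n=n_k$ in $\pi=\pi_1S$, with trivial intersection. Let $S_k\supset R_k$ be the corresponding covers, and let $\mu_k$ be the based lift of μ. For $N\ge1$, the manifold
$$S_k\times\mathbb R\,/\,(x,s+N)\sim(\mu_k^Nx,s)$$
covers $Y_1$ with degree $nN$. Remove the handlebody $R_k\times[-\varepsilon,\varepsilon]$, for a fixed small ε. Call the result $Y^\circ$ and its boundary Σ.

Each of the $2\gamma n$ edges e of $S_k$ determines a meridian $m_e\subset\Sigma$, the boundary of (cocore arc)$\times[-\varepsilon,\varepsilon]$. These meridians are disjoint. Let $\iota(x,s)=(x,-s)$ on Σ.

For $w\in\{0,1\}^{2\gamma n}$, let $\iota_w$ be ι followed by a Dehn twist along each $m_e$ with $w_e=1$. All twists have the same handedness, fixed below. Put
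$$M^1_{k,N,w}=Y^\circ\cup_{\iota_w}Y^\circ .$$
Since $\iota_w$ reverses the orientation of Σ, both copies keep their orientation.

**Proposition 4.1.** *For each N and all sufficiently large k, there is w such that*
$$\log|{\rm Tors}\,H_1(M^1_{k,N,w})|\ \ge\ n\Big(\frac{N\mathsf v}{6\pi}-C\Big).$$

Let $\mathcal Z=H_1(R_k)$ be the lattice of cellular 1-cycles, with the ℓ² inner product. Give $H=H_1(S_k)$ the quotient inner product. Let $\Phi_k$ be the action of $\mu_k^N$ on H.

**Lemma 4.2.** $\displaystyle\liminf_{k\to\infty}\frac1{2n}\log\det(1+\Phi_k^*\Phi_k)\ge\frac{N\mathsf v}{6\pi}-(\gamma-1)\log2.$

**Proof.** The reduced ℓ²-homology of the universal cover of S is concentrated in degree one, where it has von Neumann dimension $2\gamma-2$. A lift of $\mu^N$ acts on it by a bounded operator Φ, and $\Phi^*\Phi$ commutes with π.

Let Π be the fundamental group of the mapping torus of $\mu^N$. The ℓ²-chain complex of that mapping torus is the cone of $1-\Theta$. Here Θ is the map defined by $\mu^N$ on the complex of S induced up to Π. On homology, $\Theta^*\Theta$ is induced from $\Phi^*\Phi$.

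By the formula for the torsion of a cone [Lü, Theorem 3.35], the L²-torsion is $-\log\det_\Pi(1-\Theta)$, where the Fuglede–Kadison determinant is taken on first homology. By Lück–Schick ([LS]; [Lü, Theorem 4.3]), the L²-torsion equals $-N\mathsf v/6\pi$. Since $(1-\Theta)^*(1-\Theta)\le2(1+\Theta^*\Theta)$,
$$\frac{N\mathsf v}{6\pi}\le(\gamma-1)\log2+\tfrac12{\rm tr}_\pi\log(1+\Phi^*\Phi).$$

It remains to approximate the last trace. Write $\Phi_k=p_kF_kp_k$. Here $p_k$ is the projection onto harmonic 1-chains, and $F_k$ is the lift of a fixed cellular approximation of $\mu^N$. The $F_k$ are uniformly bounded.

Let κ bound the combinatorial Laplacians $\Delta_k$, and put $Q_{j,k}=(1-\Delta_k/\kappa)^j\ge p_k$. Normalized traces of the reductions of a fixed matrix over $\mathbb R\pi$ converge to its von Neumann trace. Also $\frac1n{\rm tr}\,p_k\to2\gamma-2$. Hence
$$\lim_j\lim_k\tfrac1n{\rm tr}(Q_{j,k}-p_k)=0.$$
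So we may replace $p_k$ by $Q_{j,k}$ when computing the limiting moments of $\Phi_k^*\Phi_k$. The operator $F_k^*Q_{j,k}F_k$ is the reduction of a fixed matrix over $\mathbb R\pi$. Thus all normalized moments of $\Phi_k^*\Phi_k$ converge to those of $\Phi^*\Phi$. Approximating $\log(1+x)$ uniformly by polynomials finishes the proof. ∎

**Proof of Proposition 4.1.** *Step 1: a presentation.* Let $K=\ker(\mathcal Z\to H)$, and choose a splitting $\mathcal Z=K\oplus H$. Identify $H_1(R_k,\partial R_k)$ with $\mathcal Z^*$. The natural map $j:\mathcal Z\to\mathcal Z^*$ factors through the intersection form $J:H\to H^*\subset\mathcal Z^*$.

Let $i_\pm$ be the inclusions of $R_k\times\{\pm\varepsilon\}$ in Σ. Doubling arcs defines a map $m:\mathcal Z^*\to H_1(\Sigma)$, with sign chosen so that $i_+-i_-=m\circ j$. Then $(z,a)\mapsto i_+z+m(a)$ identifies $\mathcal Z\oplus\mathcal Z^*$ with $H_1(\Sigma)$. For one choice of handedness,
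$$(\iota_w)_*(z,a)=(z,\ W_wz-jz-a),\qquad (W_wz)(z')=\sum_ew_ez_ez'_e .$$

Let $\mathcal L=\ker(H_1\Sigma\to H_1Y^\circ)$. The manifold $Y^\circ$ is $S_k\times[\varepsilon,N-\varepsilon]$ with one 1-handle for each face of $S_k$. If $(z,a)\in\mathcal L$, intersecting with the cocores of these handles shows that $a\in{\rm im}\,j$. So the element has the form $i_+z_1-i_-z_2$. Since H injects into $H_1Y^\circ$, such an element lies in $\mathcal L$ exactly when $[z_2]=\Phi_k[z_1]$. Thus
$$\mathcal L=\{(Ax,Bx):x\in\mathcal Z\},\qquad A(\kappa,h)=(\kappa,(1-\Phi_k)h),\qquad B(\kappa,h)=J\Phi_kh .$$

Put $D_w=W_wA-jA-2B$. Then $(\iota_w)_*(Ax,Bx)=(Ax,Bx+D_wx)$. By Mayer–Vietoris, the group $H_1\Sigma/(\mathcal L+(\iota_w)_*\mathcal L)$ embeds in $H_1(M^1_{k,N,w})$. The image of $\mathcal Z^*$ in this group is
$$\mathcal Z^*/(D_w\mathcal Z+B\ker A).$$
On $\ker A$ we have $D_w=-2B$. So the image of $B\ker A$ in ${\rm coker}\,D_w$ is killed by 2. As ${\rm rank}\,\mathcal Z\le2\gamma n$,
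$$|{\rm Tors}\,H_1(M^1_{k,N,w})|\ge2^{-2\gamma n}\,|\det D_w|.\tag{15}$$

*Step 2: complex weights.* This step is in the spirit of Herman's subharmonicity trick. Each $w_e$ multiplies a map of rank at most one, so $\det D_w$ is affine in each $w_e$. Let $D_{\mathbf i}$ be obtained by setting every $w_e=\sqrt{-1}$. Interpolation from the values at $w_e\in\{0,1\}$ gives
$$|\det D_{\mathbf i}|\le(1+\sqrt2)^{2\gamma n}\max_w|\det D_w|.\tag{16}$$

Changing the splitting over $\mathbb R$ multiplies $D_{\mathbf i}$ by unipotent maps, so we may use the orthogonal splitting. Identify $\mathcal Z^*_{\mathbb R}$ with $\mathcal Z_{\mathbb R}$ by the inner product. The Gram determinant of $\mathcal Z$ is a positive integer. Hence
$$|\det D_{\mathbf i}|\ge|\det G|,\qquad G=i(1-\Phi_k)-J(1+\Phi_k)\ \text{ on }H_{\mathbb C}.$$

For $x\in H_{\mathbb C}$, put $x_\pm=(1\pm\Phi_k)x$. Since J is skew and $\Phi_k^*J\Phi_k=J$, the Hermitian product $\langle Jx_+,x_-\rangle$ is real. Taking the imaginary part of $\langle Gx,x_-\rangle$ gives $|x_-|\le|Gx|$. Consequently $|Jx_+|\le2|Gx|$.

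Moreover $\|J^{-1}\|\le C$. Indeed, Poincaré duality is induced by the lift of a fixed cap product map on the cellular cochains of S, and these lifts are uniformly bounded in ℓ². Therefore
$$|x|^2+|\Phi_kx|^2=\tfrac12\big(|x_+|^2+|x_-|^2\big)\le C|Gx|^2 .$$
So $|\det G|\ge C^{-n}\det(1+\Phi_k^*\Phi_k)^{1/2}$. Combine this with (15), (16) and Lemma 4.2. ∎

## 5. Entropy when the simplicial volume is positive

If $f>0$ is only $C^{1,1}$, the Reeb field of $f\lambda_0$ is Lipschitz and still defines a flow. We need this generality for branched covers.

**Theorem 5.1.** *Let $(Y,\lambda_0)$ be a closed contact 3-manifold with $\|Y\|>0$. There is $a>0$ such that $h_{\rm top}(\varphi_{f\lambda_0})\ge a/\max f$ for every positive $f\in C^{1,1}(Y)$.*

**Proof.** Some prime summand of Y has positive simplicial volume, and is therefore virtually fibred [Ag, PW]. Finite covers preserve entropy. So we may assume that $Y=Y_1\#Y_2$, with $Y_1$ as in Section 4.

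Let $q:Y\to Y_1$ collapse the second summand. Place this summand and a base point $y_0$ away from $S\times[-3\varepsilon,3\varepsilon]$. Fix a metric adapted to $\lambda_0$, of diameter D. By scaling, it suffices to prove $h_{\rm top}\ge a$ when $f\le1$.

Let $B_d$ be the closed ball of radius d about a lift of $y_0$ in the universal cover. For a flow φ with lift $\tilde\varphi$, put
$$\mathcal G_d(\varphi,T)=\{\omega\in\pi_1Y:\ \tilde\varphi^t(B_d)\cap\omega B_d\ne\emptyset\text{ for some }t\in[0,T]\}.$$
We will find $b>0$, depending only on $(Y,\lambda_0)$, such that for every smooth $0<f\le1$ and every $T>0$,
$$e\Big(1+\frac Tb\,\#\mathcal G_D(\varphi_{f\lambda_0},T)\Big)\ \ge\ \exp\Big(\frac{\mathsf v\,T}{12\pi b}\Big).\tag{17}$$

*Step 1: contact manifolds of bounded geometry.* Pull the covers of Section 4 back to Y by q, and perform the same gluing. This gives
$$M=M^1_{k,N,w}\ \#\ (2nN\text{ copies of }Y_2).$$
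Let $W\subset M$ be the part coming from the two copies of $S_k\times[-2\varepsilon,2\varepsilon]$. Outside W, use the pullback of $\lambda_0$.

When $w=0$, the piece W is an n-fold cover of one fixed manifold $W_0$, made in the same way from S and R. For general w, it is obtained from this cover by Dehn surgeries. These take place in some of the homeomorphic lifts of 2γ disjoint solid tori in $W_0$.

A contact form given near the boundary of a compact connected oriented 3-manifold extends over the manifold if its Euler class evaluates to zero on the total boundary. Indeed, the plane field extends by obstruction theory, and Eliashberg's relative h-principle applies [BEM, Theorem 1.1].

The condition holds for $W_0$, because its four boundary surfaces cancel in pairs. It then holds for each surgered solid torus, because the contact structure already extends over the original solid torus. Fix these finitely many extensions, with adapted metrics, and lift them.

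The resulting $(M,\lambda_M,g_M)$ is Λ-bounded, with Λ independent of k, N and w. For large N its volume is at most $3nN\,{\rm Vol}(Y)$. Put $b=3C_\Lambda{\rm Vol}(Y)$.

Now fix a smooth $f\le1$ and $T>0$. Write $\varphi=\varphi_{f\lambda_0}$ and $\mathcal G=\mathcal G_D(\varphi,T)$. Let $X\subset M$ consist of the two copies of the region of heights $[3\varepsilon,N-3\varepsilon]$. Define $f_M\le1$ to be the lift of f on X and 1 on W, with a fixed interpolation between them.

On X, the Reeb flow of $f_M\lambda_M$ covers φ. On all of M, its speed is bounded above, and its periods are bounded below by some $t_0>0$. Both bounds are independent of k, N and w.

Given N, choose k so large that Proposition 4.1 applies and $\pi_k$ contains no nontrivial element of the finite set $q_*\mathcal G$. Note that $\pi_k$ is normal in $\pi_1Y_1$. Take w from that proposition, and write $M^1=M^1_{k,N,w}$.

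The first Chern class of an oriented plane field on M is divisible by 2. So the classes Γ allowed in Theorem C form a coset of ${\rm Tors}\,H_1(M)$. Project them to the summand $H_1(M^1)$. Theorem C then gives:

(∗) *Collections of closed orbits of $f_M\lambda_M$ of total period at most $bnN$ represent at least $\exp\big(n(N\mathsf v/6\pi-C)\big)$ classes in $H_1(M^1)$.*

*Step 2: counting these classes from above.* Consider such a collection. Cut each orbit of period $p\ge T$ into at most $2p/T$ segments of duration at most T. This produces at most $m=2bnN/T$ segments. Regard each orbit of period less than T as one further segment.

Mark the $2nN$ lifts of $y_0$ in M. Join each cut point to the marked set by a shortest path. Each segment thereby becomes a path between marked points. The homotopy classes of these paths, with multiplicities, determine the homology class of the collection.

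Call a segment *far* if it stays at distance greater than D from $M\setminus X$, and *near* otherwise.

- *Far closed orbits of period less than T contribute nothing.* Such an orbit projects to a loop in Y conjugate to an element of $\mathcal G$. Its image in $M^1$ lies in $S_k\times$(interval), so its class in $\pi_1Y_1$ lies in $\pi_k$. By the choice of k, that image is null-homotopic.

- *The other far segments have at most $K_1=2nN\,\#\mathcal G$ homotopy types.* Each component of X is $\pi_1$-injective in the corresponding cover of Y. So the type is determined by the initial marked point and an element of $\mathcal G$. There are at most m such segments.

- *Near segments have at most $K_2=C_2n$ types.* Here the integer $C_2$ depends on f and T, but not on k, N or w. Indeed, the associated paths have bounded length. They start at one of the $O(n)$ marked points within bounded distance of $M\setminus X$, and the geometry is bounded. There are at most $m'=m+bnN/t_0$ such segments.

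The number of multisets of size at most m drawn from K types is at most $(e(1+K/m))^m$. It is also at most $(e(1+m/K))^K$. So (∗) implies
$$n\Big(\frac{N\mathsf v}{6\pi}-C\Big)\le m\log\Big(e\Big(1+\frac{K_1}m\Big)\Big)+K_2\log\Big(e\Big(1+\frac{m'}{K_2}\Big)\Big).$$
The last term is $O(n\log N)$. Divide by $nN$ and let $N\to\infty$, to get
$$\frac{\mathsf v}{6\pi}\le\frac{2b}T\log\Big(e\Big(1+\frac Tb\,\#\mathcal G\Big)\Big).$$
This is (17).

*Step 3: entropy.* Let $0<f\le1$ be $C^{1,1}$, with flow φ. Choose smooth $f_j\le1$ converging to f in $C^1$. The Reeb fields converge uniformly. By Gronwall's inequality, the flows $\varphi_j$ converge uniformly on bounded time intervals. Thus $\mathcal G_D(\varphi_j,T)\subset\mathcal G_{D+1}(\varphi,T)$ for large j, and (17) holds with $\mathcal G_{D+1}(\varphi,T)$ on the left.

Fix $\varepsilon_0$ much smaller than the injectivity radius. Let $s(T)$ be the least size of a $(T,\varepsilon_0)$-spanning set for φ. Every lifted trajectory starting in $B_{D+1}$ stays $\varepsilon_0$-close, up to time T, to one of $O(s(T))$ lifted trajectories. Each of these has length $O(T)$. Hence
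$$\#\mathcal G_{D+1}(\varphi,T)=O\big((1+T)\,s(T)\big).$$
By (17), $h_{\rm top}(\varphi)\ge a:=\mathsf v/(12\pi b)$. ∎

## 6. Links

**Lemma 6.1.** *If $L\subset Y$ is not a graph link, there is a finite cover $p:\hat Y\to Y$, branched at most along L, with $\|\hat Y\|>0$.*

**Proof.** The exterior of L has a hyperbolic piece Q. If Q is closed, it is a connected summand of Y, and we take $\hat Y=Y$.

Otherwise Q embeds $\pi_1$-injectively in the exterior. Fix disjoint horospherical cusp tori for Q. Each torus group has only finitely many nontrivial elements of length at most 2π. The fundamental group of the exterior is residually finite, by [He] and geometrization. So there is a finite regular cover in which none of these elements lifts to a loop. Complete it to a branched cover $\hat Y$. A component $\tilde Q$ of the preimage of Q then has all its cusp slopes longer than 2π.

Cut $\hat Y$ along spheres disjoint from $\tilde Q$, and cap with balls, until every component of the complement of $\tilde Q$ is irreducible. This does not change the total simplicial volume. Each complementary component with boundary is now a solid torus or has incompressible boundary.

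By the Gromov–Thurston 2π theorem [BH], the union of $\tilde Q$ with the solid tori has a complete finite-volume metric of pinched negative curvature. So it has positive simplicial volume and incompressible, possibly empty, boundary. Additivity along incompressible tori [Gr, So] gives $\|\hat Y\|>0$. ∎

**Proof of Theorem A.** Replacing $\lambda_0$ by another contact form for ξ only changes the constant a. So we may assume that $\lambda_0=d\theta+\varrho^2d\phi$ in tubular coordinates near each component of L.

Take p from Lemma 6.1. Near a component of $p^{-1}(L)$ it has the form
$$(\hat\theta,\varrho,\hat\phi)\mapsto(l\hat\theta,\ \varrho,\ m\hat\phi+j\hat\theta),$$
with integers $l,m\ge1$ and j. Give $\hat Y$ the smooth structure in which $\varrho e^{i\hat\phi}$ is a coordinate. Then
$$p^*\lambda_0=(l+j\varrho^2)\,d\hat\theta+m\varrho^2\,d\hat\phi$$
extends to a smooth contact form $\hat\lambda_0$ on $\hat Y$.

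The Reeb field of $f\lambda_0$ is tangent to L exactly when $df|_\xi=0$ along L. In that case
$$f=f(\theta,0)+\varrho^2f_2(\theta,\varrho,\phi),$$
with $f_2$ smooth in polar coordinates up to $\varrho=0$. Hence $f\circ p$ is $C^1$ and has bounded second derivatives off $p^{-1}(L)$. So it is $C^{1,1}$.

The Reeb flow of $(f\circ p)\hat\lambda_0$ covers that of $f\lambda_0$. The fibres of p have bounded finite cardinality, so the two flows have the same entropy [Bo, Theorem 17]. Now apply Theorem 5.1 to $(\hat Y,\hat\lambda_0)$, which does not depend on f. ∎

**Proof of Corollary B.** A link of closed Reeb orbits is transverse, so necessity follows from Theorem A.

For sufficiency we use a construction like that of [GHS1]. If L is a graph link, cut Y along tori into pieces $F\times S^1$, where each F is a compact oriented surface with nonempty boundary. We can do this so that each component of L is the core of a piece $D^2\times S^1$.

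On each piece take the form $d\theta+\beta$, where $d\beta$ is an area form and $\beta=e^sd\phi$ in collar coordinates. Its Reeb field is $\partial_\theta$.

Between adjacent pieces insert $T^2\times[0,1]$ with a form $h_1(s)\,dx+h_2(s)\,dy$. The contact condition says that the curve $(h_1,h_2)$ turns strictly monotonically about the origin, in the direction fixed by the orientation. Any two germs of such curves can be joined, allowing extra turns. On these regions the Reeb flow is linear on each torus.

The components of L are closed orbits of the resulting flow. Every ergodic invariant measure is supported on a closed orbit or on a torus with a linear flow. By the variational principle, the topological entropy is zero. ∎
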